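\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pf}{\noindent{\it Proof:} }

\title[Almost K\"ahler 4-manifolds with $W^+=0$]
{Anti-self-dual almost K\"ahler metrics on blow-ups of all symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A Riemannian metric $g$ and a symplectic form $\Om$ define an {\it almost K\"ahler structure} $(g,J,\Om)$ when the endomorphism $J$ determined by $\Om=g(J\cdot,\cdot)$ is an almost complex structure. The structure is {\it strictly} almost K\"ahler if $J$ is not integrable. A central problem of the subject is to decide which curvature conditions such a structure can satisfy on a compact manifold. According to the Goldberg conjecture \cite{Go} the metric cannot be Einstein, and Sekigawa \cite{Se} proved this for non-negative scalar curvature. In dimension 4 it is not even known whether the Ricci tensor can be $J$-invariant (see \cite{ADL}).

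Many of the known integrability theorems in dimension 4 involve the positive Weyl tensor $W^+$. By the work of Apostolov and Dr\u{a}ghici \cite{AD}, completed with Kotschick \cite{ADK}, a compact almost K\"ahler 4-manifold is K\"ahler if both its Ricci tensor and $W^+$ have the algebraic form that they have on a K\"ahler surface. LeBrun \cite{LeB2} reached the same conclusion when $\delta W^+=0$ and the scalar curvature is non-negative. I.~Kim \cite{Kim3} did so when $\delta W^+=0$, the scalar curvature is constant and $c_1\cdot[\Om]\ge0$.

\vspace{0.2cm}

We do not settle the two questions about the Ricci tensor. Our concern is how much of this rigidity comes from the Weyl tensor alone. The test case is the strongest of the conditions on $W^+$, namely the {\it anti-self-duality} equation $W^+=0$. Which symplectic 4-manifolds carry a compatible solution?

For K\"ahler metrics the equation is very restrictive. It says that the scalar curvature vanishes, so the surface is rational or ruled, or is finitely covered by a torus or a K3 surface \cite{Yau}. Conversely, every ruled surface has blow-ups with scalar-flat K\"ahler metrics \cite{KLP}. Almost K\"ahler solutions with $J$-invariant Ricci tensor give nothing new, since they are K\"ahler \cite[Corollary 1]{AD}. Strictly almost K\"ahler solutions have been found by deforming scalar-flat K\"ahler metrics, an observation of Armstrong (see \cite[Remark 3]{AD}) developed in \cite{Kim1,BL}. I.~Kim \cite{Kim2} also found some on $K3\#3\CPb$. To our knowledge no compact example was known with positive Kodaira dimension, or on a manifold which has no K\"ahler structure.

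We prove that, after blowing up, there is no restriction at all.

\begin{theo}\label{th1}
Let $(M,\Om)$ be any compact symplectic 4-manifold. For every sufficiently large integer $k$, the manifold $M\#k\CPb$ admits a strictly almost K\"ahler structure $(\tilde g,\tilde J,\tilde\Om)$ with $W^+=0$. The form $\tilde\Om$ is deformation equivalent to a symplectic blow-up of $\Om$ at $k$ points.
\end{theo}

\noindent
Blowing up cannot be avoided in general, because an anti-self-dual manifold has non-positive signature. The solutions are also dense, in the following sense.

\begin{theo}\label{th2}
Let $g$ be any metric on $M$ compatible with $\Om$. The structures of Theorem \ref{th1} can be chosen so that, as $k\to\infty$,
$$\sup\big(|\tilde g-g|+|\tilde\Om-\Om|\big)\longrightarrow0,$$
where the supremum is taken outside $k$ disjoint balls of $M$, centered at the blown-up points, whose total volume tends to zero.
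\end{theo}

\noindent
Gompf \cite{Gom} showed that every finitely presented group is the fundamental group of a compact symplectic 4-manifold. Since blowing up does not change the fundamental group, we obtain:

\begin{cor}\label{c1}
Every finitely presented group is the fundamental group of a compact, anti-self-dual, strictly almost K\"ahler 4-manifold.
\end{cor}

\noindent
Similarly, a suitable blow-up of any surface of general type carries such a structure. Recall that Einstein metrics satisfy $\delta W^+=0$. If the Einstein condition in the Goldberg conjecture is weakened to this equation, then by Theorem \ref{th1} the statement fails on blow-ups of every compact symplectic 4-manifold.

\vspace{0.2cm}

Theorem \ref{th1} is a symplectic counterpart of the theorem of Taubes \cite{Ta}, which says that $M\#k\CPb$ has an anti-self-dual metric for every compact oriented $M$ and large $k$. The idea of cancelling $W^+$ by a dense array of small copies of $\CPb$ is his. Gluing a fixed number of summands goes back to Donaldson and Friedman \cite{DF} and to Floer \cite{Fl}, and \cite{Kim2} obtains almost K\"ahler metrics from such a gluing. The use of the sizes of the exceptional spheres to remove obstructions is familiar from K\"ahler geometry, see \cite{AP}.

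The existence of an anti-self-dual metric does not give Theorem \ref{th1}. A conformal class contains an almost K\"ahler metric exactly when it has a self-dual harmonic form without zeros, and this property can be lost within a connected family of anti-self-dual metrics \cite{BL}. We need pointwise control of both the metric and the harmonic form while the number of summands tends to infinity. We therefore construct the metric from the beginning, without using the results of \cite{Ta}. The manifold is divided into cells of size $\ep$. In each cell we blow up a bounded number of points at scale $\ep^2$, using six different complex structures, none of them orthogonal to $J$. The sizes are chosen to cancel the mean of $W^+$ over the cell. In a norm which keeps track of these means, the linearized equation has a uniformly bounded right inverse, and a single perturbation gives the solution.

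\vspace{0.2cm}

Section 2 contains the facts that we need about the anti-self-duality equation and about the Burns metric, which is the model for each blow-up. The anti-self-dual metric is constructed in Section 3. In Section 4 we find its nowhere vanishing harmonic form and prove Theorems \ref{th1} and \ref{th2}.

\section{The anti-self-duality equation and the Burns metric}

\subsection{Two underdetermined elliptic operators}

On an oriented Riemannian 4-manifold $(M,g)$ we have $\La^2M=\La^+M\oplus\La^-M$, and $W^+$ is a section of the bundle $\cW^+$ of symmetric traceless endomorphisms of $\La^+M$. The norm on 2-forms is normalized so that a K\"ahler form has square norm 2. For $\nu\in\La^+M$ with $|\nu|^2=2$ put
$$q(\nu)=\tfrac18\,\nu\otimes\nu-\tfrac1{12}\,{\rm id}\ \in\ \cW^+ .$$
A K\"ahler metric with K\"ahler form $\nu$ and scalar curvature $s$ has $W^+=s\,q(\nu)$.

If $g'$ is a second metric, then $g'=g(A\cdot,A\cdot)$ for a unique positive symmetric $A$. We always use the isometry $A$ to identify the bundles $\La^\pm$ and $\cW^+$ of $g'$ with those of $g$. For a symmetric tensor $h$ with $|h|<\frac12$ we can then write
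\begin{equation}\label{expand}
\begin{split}
W^+(g+h)&=W^+(g)+D_gh+Q_g(h),\\
Q_g(h)&=h*\na^2h+\na h*\na h+h*h*R .
\end{split}
\end{equation}
Here $D_g$ is linear, $R$ is the curvature of $g$, and $*$ denotes contractions whose coefficients are universal smooth functions of $h$. Conformal covariance of $W^+$ gives
\begin{equation}\label{conf}
D_{u^2g}(u^2h)=u^{-2}D_gh .
\end{equation}
If $W^+(g)=0$, every Lie derivative of $g$ lies in the kernel of $D_g$.

Up to a non-zero factor, the symbol of $D_g$ at $\xi\neq0$ sends $h$ to the traceless part of the form $(\phi,\psi)\mapsto h(\iota_\xi\phi,\iota_\xi\psi)$ on $\La^+M$. It is surjective, because $\iota_\xi$ maps $\La^+M$ isomorphically onto $\xi^\perp$. The symbol of $d^-:\Gamma(T^*M)\to\Gamma(\La^-M)$ is surjective too. So when $M$ is compact, inverting the elliptic operators $D_gD_g^*$ and $d^-(d^-)^*$ gives pseudo-differential operators $G$ and $G'$, of orders $-2$ and $-1$, with
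\begin{equation}\label{green}
D_gG=1-\Pi,\qquad d^-G'=1-\Pi' .
\end{equation}
Here $\Pi$ and $\Pi'$ are the $L^2$-projections onto the finite-dimensional spaces $\ker D_g^*$ and of closed anti-self-dual forms. Besides the Schauder estimates we use the standard bounds on the kernels,
\begin{equation}\label{kernel}
|\na_x^a\na_y^bG(x,y)|\le C\,d(x,y)^{-2-a-b},\qquad
|\na_x^aG'(x,y)|\le C\,d(x,y)^{-3-a}.
\end{equation}

Our manifolds will come with a {\it scale}. This is a positive function $r$ such that the ball about $x$ whose radius is a fixed small multiple of $r(x)$ has uniformly bounded geometry in the metric $r(x)^{-2}g$. For a tensor $T$ we define the local H\"older norm
$$|T|_l(x)=\sum_{a\le l}r(x)^a\sup|\na^aT|+r(x)^{l+1/2}\,[\na^lT]_{1/2},$$
computed on that ball. We write $\lesssim$ for an inequality up to a uniform constant, and $T=O(f)$ for $|T|_0\lesssim f$. If $g'$ and $g''$ are uniformly equivalent and $|g'-g''|_2\le\eta\lesssim1$, the expressions in local coordinates show that
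\begin{equation}\label{compare}
W^+(g')-W^+(g'')=O(\eta r^{-2}),\qquad D_{g'}h-D_{g''}h=O(\eta r^{-2}|h|_2).
\end{equation}

\subsection{The Burns metric}

Let $g^0$ be the Euclidean metric of $\R^4$, and let $\nu$ be a constant self-dual form with $|\nu|^2=2$. It is the K\"ahler form of a complex structure, with coordinates $z=(z_1,z_2)$. Let $\pi:B\to\R^4$ be the complex blow-up of the origin. The form $\frac{\sqrt{-1}}2\partial\bar\partial\log|z|^2$ is pulled back from $\CP^1$, so it extends smoothly to $B$. Let $\gamma\ge0$ be the corresponding symmetric tensor. For $m>0$ the {\it Burns metric}
$$g^m=\pi^*g^0+m\gamma$$
is a scalar-flat K\"ahler metric on $B$ (see \cite{LeB1}). In particular it is anti-self-dual. A dilation identifies $g^m$ with $m\,g^1$, and $r=(1+|z|^2)^{1/2}$ is a scale for $g^1$.

The inversion $z\mapsto z/|z|^2$ takes $\bar g=r^{-4}g^1$ to the Fubini--Study metric. Thus $\bar g$ extends smoothly to $B\cup\{\infty\}=\CPb$. We use the known fact that this metric is unobstructed: {\it the operator $D_{\bar g}$ is surjective on $\CPb$}. Indeed, its complexified cokernel is the second cohomology of the tangent sheaf of the twistor space, which is a flag manifold, and this group vanishes; see \cite{DF,KK}.

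The first lemma computes the contribution of one blow-up to the mean of $W^+$.

\begin{Lemma}\label{lem1}
Let $\chi$ be a smooth, compactly supported function on $\R^4$, equal to 1 near the origin. Then $D_{g^0}(\chi\gamma)$ has compact support in $\R^4\setminus\{0\}$, and
$$\int_{\R^4\setminus\{0\}}D_{g^0}(\chi\gamma)\,dV=-4\pi^2q(\nu).$$
\end{Lemma}
\pf Differentiating $W^+(g^m)=0$ at $m=0$ gives $D_{g^0}\gamma=0$ away from the origin, which proves the first claim. The operator $D_{g^0}$ has constant coefficients and no terms of lower order. So the integral does not change if we add to $\chi\gamma$ a tensor with compact support in $\R^4\setminus\{0\}$. We may therefore replace $\chi\gamma$ by the K\"ahler variation $\frac{\sqrt{-1}}2\partial\bar\partial f$, where $f=\chi\log|z|^2$. The variation of $W^+$ is then $\dot s\,q(\nu)$, with $\dot s=-\frac14\Delta^2f$ and $\Delta=\sum\partial_a^2$. As a distribution, $\Delta^2f$ has total integral zero and equals $-16\pi^2\delta_0$ near the origin. Hence $\dot s$ has integral $-4\pi^2$ over $\R^4\setminus\{0\}$. $\square$

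\begin{Lemma}\label{lem2}
Let $\Om\in\La^+\R^4$ have square norm 2. There are six self-dual forms $\nu^1,\dots,\nu^6$ of square norm 2, with $\langle\nu^a,\Om\rangle\ge2/\sqrt5$, such that the $q(\nu^a)$ span $\cW^+$ and have sum zero.
\end{Lemma}
\pf Take a regular icosahedron in $\La^+\R^4$, centered at the origin, with $\Om$ as a vertex. Let the $\nu^a$ be $\Om$ and its five neighbours. The angle between any two of them has cosine $\pm1/\sqrt5$. So, up to a positive factor, the Gram matrix of the $q(\nu^a)$ has entries $1-\frac13$ on the diagonal and $\frac15-\frac13$ elsewhere. This matrix has rank $5=\dim\cW^+$, and its kernel is spanned by $(1,\dots,1)$. $\square$

\begin{Lemma}\label{lem3}
On $(B,g^1)$ the following equations have solutions which depend linearly on the data.
\begin{enumerate}
\item[{\rm (i)}] If $e$ is a section of $\cW^+$ with $|e|_0\le r^{-15/4}$, then $e=D_{g^1}h$ with $|h|_2\lesssim r^{-7/4}$.
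\item[{\rm (ii)}] If $\zeta$ is an anti-self-dual form with $|\zeta|_0\le r^{-1/8}$, then $\zeta=(d\xi+\kappa)^-$. Here $|\xi|_1\lesssim r^{7/8}$, and $\kappa$ is a bounded multiple of a fixed closed form with compact support.
\end{enumerate}
\end{Lemma}
\pf We work on $(\CPb,\bar g)$. Let $t\approx1/r$ be the distance from $\infty$, and use it as the scale.

(i) By (\ref{conf}) we must solve $D_{\bar g}\bar h=\bar e$, where $\bar e=r^4e=O(t^{-1/4})$, with $|\bar h|_2\lesssim t^{7/4}$. Here $\Pi=0$, so $G\bar e$ solves the equation. It is of class $C^1$, since $\bar e\in L^8$. Near a given point, apply the Schauder estimate to the part of $\bar e$ supported within distance $t/2$, and (\ref{kernel}) to the rest. This gives $\na^2G\bar e=O(t^{-1/4})$.

Every 1-jet of a symmetric tensor at $\infty$ is the 1-jet of a Lie derivative $L_X\bar g$, and the smooth vector field $X$ can be chosen linearly in the jet. Let $\bar h=G\bar e-L_X\bar g$ have vanishing 1-jet at $\infty$. Then $D_{\bar g}\bar h=\bar e$ and $\na^2\bar h=O(t^{-1/4})$. Two integrations along the geodesics from $\infty$ give the required bound.

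(ii) In the metric $\bar g$ we have $\zeta=O(t^{-31/8})$, so $\zeta\in L^p$ for some $p>1$. The same splitting gives $|G'\zeta|_1\lesssim t^{-23/8}$. In the metric $g^1$ this reads $|G'\zeta|_1\lesssim r^{7/8}$. The closed anti-self-dual forms on $\CPb$ form a line. Write a generator as $\kappa_0+d\xi_0$, where $\kappa_0$ vanishes near $\infty$ and $\xi_0$ is smooth on $\CPb$. If $\Pi'\zeta=a(\kappa_0+d\xi_0)$, take $\xi=G'\zeta+a\xi_0$ and $\kappa=a\kappa_0$. $\square$

\section{Anti-self-dual metrics on blow-ups}

From now on $(M,g,J,\Om)$ is a fixed compact almost K\"ahler 4-manifold and $k$ is large. All constants depend only on $(M,g,\Om)$.

\subsection{The approximate solution}

There is a constant $C_1$ such that, for small $\ep$, every maximal $\ep$-separated set $\{y_1,\dots,y_N\}\subset M$ satisfies $C_1^{-1}\le N\ep^4\le C_1$. We put
$$\ep=(6C_1/k)^{1/4}$$
and fix such a set. Then $6N\le k\le6C_1^2N$. Choose a partition of unity $\{\psi_j\}$ such that $\psi_j$ is supported in the ball $B(y_j,2\ep)$, equals 1 on $B(y_j,\ep/4)$, and satisfies $|\na^l\psi_j|\lesssim\ep^{-l}$. One is obtained by normalizing cut-off functions of the $\ep/8$-neighbourhoods of the Voronoi cells.

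Over $B(y_j,2\ep)$ we trivialize all bundles by radial parallel transport. The {\it cell means} of a section $e$ of $\cW^+$ are
$$\mu_j(e)=\ep^{-4}\int_M\psi_j\,e\,dV_g\ \in\ \cW^+_{y_j}.$$

Choose $k$ points $x_i$, divided into groups $\{x_i:i\in I_j\}$, each with at least six and at most a bounded number of elements. For a small constant $c>0$ we can arrange that the balls $B(x_i,4c\ep)$, $i\in I_j$, are disjoint and contained in $B(y_j,\ep/4)$. Apply Lemma \ref{lem2} to $\Om(y_j)$, and assign to each $i\in I_j$ one of the six forms, so that all six occur. Call this form $\nu_i$, and regard it also as a form at $x_i$. There are numbers $m_i$ with $1\le m_i\lesssim1$ and
\begin{equation}\label{balance}
4\pi^2\sum_{i\in I_j}m_i\,q(\nu_i)=\mu_j(W^+(g))\qquad\mbox{for every }j .
\end{equation}
Indeed, the right-hand side is a combination of the six tensors $q(\nu^a)$ with bounded coefficients. We add the same large constant to all six coefficients, and then divide each coefficient among the points to which that form is assigned.

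Take normal coordinates $z$ at $x_i$, complex with respect to $\nu_i$, and blow up the origin. Doing this for all $i$ gives
$$\pi:M_k=M\#k\CPb\longrightarrow M .$$
Let $U_i=\{|z|<2c\ep\}\subset M_k$, and let $\gamma_i$ be the tensor $\gamma$ on $U_i$. Let $\chi_i=\chi(|z|/c\ep)$, where $\chi$ is a fixed cut-off function which equals 1 on $[0,1]$ and is supported in $[0,2)$. We define
$$\tau_i=\ep^4\chi_i\gamma_i,\qquad g_\ep=\pi^*g+\sum_im_i\tau_i .$$
This is a smooth metric on $M_k$. If $\rho$ is the distance in $M$ to the set $\{x_i\}$, then
$$r=(\rho^2+\ep^4)^{1/2}$$
is a scale for $g_\ep$, and $\ep^2\le r\lesssim\ep$. Let $g_i$ be the Burns metric $g^{m}$ with $m=m_i\ep^4$, on $U_i$. For each $l$ we have
\begin{equation}\label{close}
|g_\ep-g_i|_l\lesssim r^2\ \mbox{ on }U_i,\qquad
|g_\ep-g|_l\lesssim\ep^4r^{-2}\ \mbox{ on }\{\rho\ge\ep^2\},
\end{equation}
and in both cases the two metrics are uniformly equivalent. Where $\rho\ge\ep^2$, this holds because $g-g^0$ vanishes to second order at $x_i$ and the coefficients of $\gamma_i$ are homogeneous of degree $-2$. Where $\rho\lesssim\ep^2$, the map $\pi$ becomes a fixed smooth map after rescaling by $\ep^{-2}$. So there $|\pi^*T|_l$ is bounded, for any tensor $T$ on $M$, by the corresponding norm of $T$ at scale $\ep^2$. It follows from (\ref{close}) that the curvature of $g_\ep$ is $O(\ep^4r^{-4})$.

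We write $D_\ep$, $D_i$, $D_0$ for the operators of $g_\ep$, $g_i$, $g^0$. Away from the exceptional spheres, the bundle $\cW^+$ of $g_\ep$ is identified isometrically with that of $g$, so its sections have cell means as well. On $B(x_i,2c\ep)$ the radial trivialization and $dV_g$ agree with the Euclidean ones up to $O(\ep^2)$. On the annulus $c\ep\le|z|\le2c\ep$ the metrics $g$, $g^0$, $g_i$, $g_\ep$ all agree up to $O(\ep^2)$.

\begin{Lemma}\label{lem4}
We have $W^+(g_\ep)=O(1)$, and $|\mu_j(W^+(g_\ep))|\lesssim\ep$ for every $j$.
\end{Lemma}
\pf Outside the $U_i$ we have $g_\ep=g$. On $U_i$ the first bound follows from (\ref{compare}) and (\ref{close}), since $W^+(g_i)=0$. On the part of $U_i$ where $|z|\ge\ep^{3/2}$, we get from (\ref{expand}) and (\ref{compare})
$$W^+(g_\ep)=W^+(g)+m_iD_0\tau_i+O(\ep^4r^{-2}+\ep^8r^{-6}).$$
The integral of the error term is $\lesssim\ep^5$, and the rest of $U_i$ has $g$-volume $\lesssim\ep^6$. For $i\in I_j$ we have $\psi_j=1$ on $U_i$. Thus Lemma \ref{lem1} gives
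$$\mu_j(W^+(g_\ep))=\mu_j(W^+(g))-4\pi^2\sum_{i\in I_j}m_i\,q(\nu_i)+O(\ep),$$
and we conclude by (\ref{balance}). $\square$

\subsection{The linearized equation}

We begin with two estimates on $M$. The first expresses the gain which comes from vanishing cell means.

\begin{Lemma}\label{lem5}
Use the constant scale $\ep$ on $(M,g)$.
\begin{enumerate}
\item[{\rm (i)}] If $|e|_0\le1$ and $\mu_j(e)=0$ for all $j$, then
$$|Ge|\lesssim\ep,\qquad|\na Ge|\lesssim\ep|\log\ep|,\qquad|\na^2Ge|_0\lesssim1,\qquad|\Pi e|_0\lesssim\ep .$$
\item[{\rm (ii)}] If $|\zeta|_0\le1$, then $|dG'\zeta+\Pi'\zeta|_0\lesssim|\log\ep|$.
\end{enumerate}
\end{Lemma}
\pf (i) Fix $x\in M$, write $e=\sum\psi_je$, and put $d_j=d(x,y_j)$. There are boundedly many $j$ with $d_j\le8\ep$. For these the Schauder estimate gives $|G(\psi_je)|_2\lesssim\ep^2$. For the other $j$ we use that $\psi_je$ has integral zero, and replace $G(x,y)$ by $G(x,y)-G(x,y_j)$. By (\ref{kernel}),
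$$|\na^aG(\psi_je)|\lesssim\ep^5d_j^{-3-a}\qquad\mbox{near }x .$$
The number of $j$ with $d\le d_j\le2d$ is $\lesssim(d/\ep)^4$. So the total is $\lesssim\ep\sum d^{1-a}$, where $d$ runs over the dyadic numbers between $\ep$ and the diameter of $M$. For $a=0,1,2,3$ this gives $\ep$, $\ep|\log\ep|$, $1$, $\ep^{-1}$ respectively. The same subtraction in the smooth kernel of $\Pi$ gives the last bound.

(ii) We use the same decomposition, without subtraction. The near terms are $O(1)$. The far terms satisfy $|\na^adG'(\psi_j\zeta)|\lesssim\ep^4d_j^{-4-a}$, with total $|\log\ep|$ for $a=0$ and $\ep^{-1}$ for $a=1$. Finally, $\Pi'\zeta=O(1)$. $\square$

\vspace{0.2cm}

On $(M_k,g_\ep)$, with the scale $r$, introduce the weight
$$v=(\ep^2/r)^{7/4}.$$
It satisfies
\begin{equation}\label{weight}
\ep^4r^{-2}\le v\le1,\qquad vr^{-2}\gtrsim\ep^{-1/4},
\end{equation}
and integration in polar coordinates about the points $x_i$ gives
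\begin{equation}\label{integrals}
\ep^{-4}\int\psi_j\,vr^{-2}\,dV_g\lesssim\ep^{-1/4},\qquad
\ep^{-4}\int\psi_j\,v^2r^{-2}\,dV_g\lesssim1 .
\end{equation}
Let $X$ be the space of symmetric tensors of class $C^{2,1/2}$ on $M_k$, and $Y$ the space of sections of $\cW^+$ of class $C^{0,1/2}$, with the norms
\begin{align*}
\|h\|_X&=\sup\Big(\frac{|h|}{v+\ep^{1/2}}+\frac{|\na h|}{vr^{-1}+\ep^{1/2}}+\frac{|\na^2h|_0}{vr^{-2}}\Big),\\
\|e\|_Y&=\sup\frac{|e|_0}{vr^{-2}}+\max_j|\mu_j(e)| .
\end{align*}
By (\ref{integrals}),
\begin{equation}\label{crude}
|e|_0\le\eta\,vr^{-2}\quad\Longrightarrow\quad\|e\|_Y\lesssim\eta\,\ep^{-1/4}.
\end{equation}
For tensors supported in one $U_i$, the means do not suffer this loss.

\begin{Lemma}\label{lem6}
If $h$ has compact support in $U_i$ and $|h|_2\le v$, then $|\mu_j(D_\ep h)|\lesssim1$ and $|\mu_j(D_ih)|\lesssim1$ for all $j$.
\end{Lemma}
\pf We may assume that $i\in I_j$. Use a cut-off function to write $h=h_1+h_2$, with $h_1$ supported in $\{|z|\le2\ep^2\}$ and $h_2$ in $\{|z|\ge\ep^2\}$. The section $D_\ep h_1$ is $O(\ep^{-4})$ on a set of $g$-volume $\lesssim\ep^8$, so its mean is bounded. For $h_2$ we compare $g_\ep$ with $g$, and then $g$ with $g^0$. By (\ref{compare}), (\ref{close}) and (\ref{weight}),
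$$D_\ep h_2\;dV_g=\big(D_0h_2+O(v^2r^{-2}+\ep^2vr^{-2})\big)\,dV_{g^0}.$$
The first term has integral zero, and the others are controlled by (\ref{integrals}). The same applies to $D_ih-D_\ep h=O(\ep^2vr^{-2})$. $\square$

\begin{prop}\label{prop1}
For large $k$, the operator $D_\ep:X\to Y$ has a right inverse $P$ whose norm is bounded independently of $k$.
\end{prop}
\pf Let $\|e\|_Y\le1$. We construct an approximate solution, linear in $e$, in three steps.

\vspace{0.1cm}
\noindent
(a) {\it Solving near the exceptional spheres.} Rescaling Lemma \ref{lem3}(i) gives tensors $h_i$ with $D_ih_i=\chi_ie$ and $|h_i|_2\lesssim v$. Put
$$e'=e-\sum_iD_i(\chi_ih_i).$$
This section vanishes where $\rho\le c\ep$, and it is $O(\ep^{-1/4})$ elsewhere. Its cell means are bounded, by Lemma \ref{lem6}.

\vspace{0.1cm}
\noindent
(b) {\it Removing the means.} The metrics $g_i+t\ep^4\gamma_i$ are Burns metrics for small $t$. Hence $D_i\tau_i=0$ where $|z|\le c\ep$. On the remaining annulus, $D_i\tau_i=D_0\tau_i+O(\ep^2)=O(1)$. By Lemma \ref{lem1},
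$$\mu_j(D_i\tau_i)=-4\pi^2q(\nu_i)+O(\ep^2)\qquad(i\in I_j),$$
while $\mu_j(D_i\tau_i)=0$ for $i\notin I_j$. Lemma \ref{lem2} now provides bounded numbers $t_i$, linear in $e$, such that all the cell means of
$$e''=e'-\sum_it_iD_i\tau_i$$
are zero. Again $e''$ vanishes where $\rho\le c\ep$, and $e''=O(\ep^{-1/4})$.

Put $h'=\sum_i(\chi_ih_i+t_i\tau_i)$. Since $|\tau_i|_2\lesssim\ep^4r^{-2}\le v$, we have $|h'|_2\lesssim v$, and so $\|h'\|_X\lesssim1$. By (\ref{compare}) and (\ref{close}),
\begin{equation}\label{inner}
D_\ep h'=e-e''+O(\ep^2vr^{-2}).
\end{equation}

\vspace{0.1cm}
\noindent
(c) {\it Solving on $M$.} Regard $e''$ as a section over $M$, and put $h''=\pi^*Ge''$. Lemma \ref{lem5}(i) applies to a constant multiple of $\ep^{1/4}e''$. Since $r\lesssim\ep$, it gives $|h''|_2\lesssim\ep^{3/4}$. Where $\rho\ge\ep^2$, the connections of $g_\ep$ and $g$ differ by a tensor $S$ with $|S|_1\lesssim\ep^4r^{-3}$. Therefore
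\begin{align*}
|\na h''|&\lesssim\ep^{3/4}|\log\ep|+\ep^{3/4}\,\ep^4r^{-3},\\
|\na^2h''|_0&\lesssim\ep^{-1/4}+\ep^{3/4}\,\ep^4r^{-4},\\
D_\ep h''&=e''+O(\ep^{3/4}\,\ep^4r^{-4}).
\end{align*}
For the last line we used (\ref{green}), (\ref{compare}) and $\Pi e''=O(\ep^{3/4})$. Where $\rho\le\ep^2$, the same three estimates follow directly from $|h''|_2\lesssim\ep^{3/4}$, because $r\approx\ep^2$ and $e''=0$ there. In view of (\ref{weight}), they show that
\begin{equation}\label{outer}
\|h''\|_X\lesssim1,\qquad D_\ep h''=e''+O(\ep^{3/4}vr^{-2}).
\end{equation}

\vspace{0.1cm}
The operator $P_0e=h'+h''$ is thus uniformly bounded. By (\ref{inner}), (\ref{outer}) and (\ref{crude}), the norm of $D_\ep P_0-1$ on $Y$ is $\lesssim\ep^{1/2}$. We take $P=P_0(D_\ep P_0)^{-1}$. $\square$

\subsection{The nonlinear equation}

\begin{prop}\label{prop2}
For large $k$ there is a smooth metric $\hat g$ on $M_k$ with
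$$W^+(\hat g)=0,\qquad|\hat g-g_\ep|_1\lesssim\ep^{1/4}.$$
\end{prop}
\pf Write $F(h)=W^+(g_\ep+h)$ and $Q=Q_{g_\ep}$. Lemma \ref{lem4} and (\ref{weight}) give $\|F(0)\|_Y\lesssim\ep^{1/4}$. The curvature of $g_\ep$ is $O(vr^{-2})$. So (\ref{expand}) and (\ref{weight}) show that, for $h_1,h_2$ in a fixed small ball of $X$,
$$|Q(h_1)-Q(h_2)|_0\lesssim(\|h_1\|_X+\|h_2\|_X)\,\|h_1-h_2\|_X\;(v+\ep^{1/2})\,vr^{-2}.$$
By (\ref{integrals}), the function $(v+\ep^{1/2})vr^{-2}$ has bounded cell means. Hence
$$\|Q(h_1)-Q(h_2)\|_Y\lesssim(\|h_1\|_X+\|h_2\|_X)\,\|h_1-h_2\|_X .$$
By Proposition \ref{prop1}, the map $e\mapsto-F(0)-Q(Pe)$ is a contraction of a ball of radius $C\ep^{1/4}$ in $Y$. If $e$ is its fixed point, then $h=Pe$ satisfies $F(h)=0$ and $\|h\|_X\lesssim\ep^{1/4}$. In particular $|h|_2\lesssim\ep^{1/4}$.

It remains to replace $h$ by a nearby smooth solution. In this step $k$ is fixed, so no uniformity is needed. Let $L$ be the derivative of $F$ at $h$. The operator $LP$ is close to the identity of $Y$, so $L$ maps $X$ onto $Y$. Fix $p>8$ and regard $F$ as a smooth map from a neighbourhood of $h$ in $W^{2,p}$ to $L^p$. Since $h$ is uniformly small, $LD_\ep^*:W^{4,p}\to L^p$ is elliptic, and therefore Fredholm. The image of $L$ in $L^p$ is then closed. It contains the dense subspace $Y$, so $L$ is onto.

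Choose a finite-dimensional space $V$ of smooth tensors such that $(u,\sigma)\mapsto L(D_\ep^*u+\sigma)$ maps $W^{4,p}\oplus V$ onto $L^p$. Let $h_s$ be a smooth tensor close to $h$ in $W^{2,p}$. The implicit function theorem gives a small pair $(u,\sigma)$ with
$$F(h_s+D_\ep^*u+\sigma)=0 .$$
This is a quasilinear elliptic equation of order four for $u$, with smooth data, so $u$ is smooth. The metric $\hat g=g_\ep+h_s+D_\ep^*u+\sigma$ can be taken arbitrarily close to $g_\ep+h$ in $W^{2,p}\subset C^{1,1/2}$. $\square$

\vspace{0.2cm}
\noindent
{\bf Remark 1.} In this section $\Om$ served only to position the icosahedra. With arbitrary positions, the argument applies to every compact oriented Riemannian 4-manifold, and gives another proof of the theorem of \cite{Ta}. $\Diamond$

\section{A self-dual harmonic form without zeros}

We now use that none of the forms $\nu_i$ is orthogonal to $\Om$. In the coordinates at $x_i$ write
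$$\Om(x_i)=\theta_i\nu_i+\Phi_i,$$
where $\Phi_i$ is the real part of a constant multiple of $dz_1\wedge dz_2$. By Lemma \ref{lem2}, $\theta_i\ge1/\sqrt5-O(\ep)\ge1/3$. Let $\omega_i$ be the K\"ahler form of the Burns metric $g_i$, and put
$$\Om_i=\theta_i\omega_i+\pi^*\Phi_i .$$
This form is closed, bounded, and self-dual for $g_i$. Its two terms are orthogonal, so its length is at least $\sqrt2\,\theta_i$. Note that $\pi^*\Phi_i$ vanishes along the exceptional sphere; this is why we need $\theta_i\ne0$.

These models are joined to $\Om$ by the closed form
\begin{equation}\label{omep}
\Om_\ep=\pi^*\Om+\sum_i\theta_im_i\ep^4\,\frac{\sqrt{-1}}2\,\partial\bar\partial\Big(\chi_i\log\frac{|z|^2}{\ep^2}\Big),
\end{equation}
in which each summand is extended smoothly across its exceptional sphere. Outside the $U_i$ we have $\Om_\ep=\Om$, and on $U_i$ we have $\Om_\ep=\Om_i+O(\ep)$. Hence, with respect to $g_\ep$,
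\begin{equation}\label{almost}
\Om_\ep=O(1),\qquad\Om_\ep^-=O(\ep),\qquad|\Om_\ep^+|\ge1/3 .
\end{equation}
To remove the anti-self-dual part we use the following norm on 2-forms of class $C^{0,1/2}$:
$$\|\beta\|=\sup\,(r/\ep)^{1/8}\,|\beta|_0 .$$
Thus $\|\beta\|\lesssim\sup|\beta|_0\le\ep^{-1/8}\|\beta\|$.

\begin{Lemma}\label{lem7}
For large $k$, the map $\beta\mapsto\beta^-$ from closed 2-forms to anti-self-dual forms on $(M_k,\hat g)$ has a right inverse of norm $\lesssim|\log\ep|$.
\end{Lemma}
\pf Consider first the metric $g_\ep$, and let $\zeta$ be anti-self-dual with $\|\zeta\|\le1$. Rescaling Lemma \ref{lem3}(ii), we write $\chi_i\zeta$ as the anti-self-dual part of $d\xi_i+\kappa_i$ with respect to $g_i$. Here $|\xi_i|_1\lesssim r(\ep/r)^{1/8}$, while $\kappa_i$ is closed, supported where $r\lesssim\ep^2$, and of size $O(\ep^{-1/8})$. The closed form
$$\beta'=\sum_i\big(d(\chi_i\xi_i)+\kappa_i\big)$$
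has $\|\beta'\|\lesssim1$. By (\ref{close}), its anti-self-dual part for $g_\ep$ is $\zeta-\zeta'$, up to an error of norm $\lesssim\ep^2$. The remainder $\zeta'$ comes from the cut-off functions. It is $O(1)$ and vanishes where $\rho\le c\ep$.

Regard $\zeta'$ as an anti-self-dual form on $(M,g)$. The form $dG'\zeta'+\Pi'\zeta'$ is closed and has anti-self-dual part $\zeta'$. By Lemma \ref{lem5}(ii), its pull-back $\beta''$ to $M_k$ is $O(|\log\ep|)$. With respect to $g_\ep$,
$$(\beta'')^-=\zeta'+O(\ep^4r^{-2}|\log\ep|).$$
This follows from (\ref{close}) where $\rho\ge\ep^2$, and from the bound on $\beta''$ elsewhere. Since $\ep^4r^{-2}\le\ep^{1/8}(\ep/r)^{1/8}$, the error has norm $\lesssim\ep^{1/8}|\log\ep|$.

Thus $\zeta\mapsto\beta'+\beta''$ is a linear map of norm $\lesssim|\log\ep|$, and it is a right inverse up to an error which tends to zero. By Proposition \ref{prop2}, passing from $g_\ep$ to $\hat g$ adds an error of norm $\lesssim\ep^{1/4}|\log\ep|$. A Neumann series completes the proof. $\square$

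\vspace{0.2cm}
\noindent
{\bf Proof of Theorem \ref{th1}:} Choose a metric $g$ compatible with $\Om$, and let $\hat g$ be the metric of Proposition \ref{prop2}. By (\ref{almost}), the anti-self-dual part of $\Om_\ep$ with respect to $\hat g$ is $O(\ep^{1/4})$. Lemma \ref{lem7} gives a closed form $\beta$ with the same anti-self-dual part and with
\begin{equation}\label{beta}
|\beta|_0\lesssim\ep^{1/8}|\log\ep| .
\end{equation}
The form $\tilde\Om=\Om_\ep-\beta$ is closed and self-dual for $\hat g$. It is therefore harmonic and smooth. By (\ref{almost}) and (\ref{beta}) it has no zeros when $k$ is large. In the conformal metric
$$\tilde g=\frac{|\tilde\Om|_{\hat g}}{\sqrt2}\;\hat g$$
it is self-dual of square norm 2. So $\tilde\Om=\tilde g(\tilde J\cdot,\cdot)$ for an orthogonal almost complex structure $\tilde J$. The structure $(\tilde g,\tilde J,\tilde\Om)$ is almost K\"ahler, and $W^+(\tilde g)=0$.

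\vspace{0.1cm}
Next we show that $\tilde J$ is not integrable for large $k$. Suppose that it is integrable for infinitely many $k$. For each of them choose a point $x_i$ at which $\nu_i$ is one of the five neighbouring vertices in Lemma \ref{lem2}. Rescale $U_i$ so that $g_i$ becomes $g^1$. On compact subsets of $B$, the rescaled metrics $\hat g$ converge to $g^1$ in $C^{1,1/2}$. Along a subsequence, the rescaled forms $\tilde\Om$ converge uniformly to
$$\Om_\infty=\frac1{\sqrt5}\,\omega+\pi^*\Phi ,$$
where $\omega$ is the K\"ahler form of $g^1$ and $\Phi\ne0$ is the real part of a constant $(2,0)$-form. As the forms are closed and co-closed, elliptic estimates improve this to convergence in $C^1$. Hence the almost complex structure determined by $g^1$ and $\Om_\infty$ is integrable.

The metric $|\Om_\infty|\,g^1$ is then K\"ahler and anti-self-dual, so it is scalar-flat. Since $g^1$ is also scalar-flat, the function $|\Om_\infty|^{1/2}$ is harmonic on $B$. It has a limit at infinity, so it is constant by the maximum principle. But $|\Om_\infty|^2=\frac25+|\pi^*\Phi|^2$, and $\pi^*\Phi$ vanishes exactly on the exceptional sphere. This is a contradiction.

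\vspace{0.1cm}
Finally we identify the deformation class. By (\ref{almost}) and (\ref{beta}), the segment from $\tilde\Om$ to $\Om_\ep$ consists of symplectic forms. Now move each $\nu_i$ to $\Om(x_i)$ along the shortest arc, keeping $m_i$ fixed. Then deform the normal coordinates, through charts with uniform bounds, to Darboux coordinates with the same differential at $x_i$. This gives a smooth family of blow-ups, each carrying the form (\ref{omep}). Throughout the deformation $\theta_i\ge1/3$ and $\Om=\Om(x_i)+O(|z|)$. So $\Om_\ep=\Om_i+O(\ep)$ continues to hold on $U_i$, and all these forms are symplectic. At the end $\theta_i=1$ and $\Phi_i=0$, and (\ref{omep}) is the usual symplectic blow-up of $\Om$. $\square$

\vspace{0.2cm}
\noindent
{\bf Proof of Theorem \ref{th2}:} Start the construction from the given metric $g$. The balls $B(x_i,\ep^{3/2})$ are disjoint, and their total volume is $\lesssim k\ep^6\lesssim\ep^2$. Outside them, $g_\ep-g$ and $\Om_\ep-\Om$ are $O(\ep)$. By Proposition \ref{prop2} and (\ref{beta}), $\hat g-g$ and $\tilde\Om-\Om$ tend uniformly to zero there. The conformal factor $|\tilde\Om|_{\hat g}/\sqrt2$ then tends uniformly to 1, so the same holds for $\tilde g-g$. $\square$

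\vspace{0.2cm}
\noindent
{\bf Remark 2.} An anti-self-dual almost K\"ahler metric has scalar curvature $s=-\frac34|\na J|^2$ and star-scalar curvature $s/3$ (see \cite[Section 2.1]{AD}). Since $c_1\cdot[\Om]$ is a positive multiple of the integral of their sum, our examples have $c_1\cdot[\tilde\Om]<0$. This is consistent with Theorem \ref{th2} even when $M=\CP^2$. Each of the $k$ exceptional spheres has area comparable to $1/k$, so their total contribution to $c_1\cdot[\tilde\Om]$ does not tend to zero. $\Diamond$

\end{document}
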